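\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\kappabar}{\bar{\kappa}}
\newcommand{\tmf}{\mathit{tmf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exmp}[theorem]{Example}
\numberwithin{equation}{section}

\title[The synthetic sphere modulo nilpotents]
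{The $H\mathbb{F}_2$-synthetic sphere modulo nilpotents\\ and its image in topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bigraded homotopy ring of the $\h\bF_p$-synthetic sphere encodes the Adams spectral sequence of the sphere. We prove that every class of positive stem on the Adams $\E_2$-page has a power which is a boundary, and deduce that in positive stems this ring is $F$-isomorphic to the cohomology of the Steenrod algebra $\cA$. At $p=2$, we identify the spectrum of that cohomology with an explicit space of orbits and determine, up to powers, its image in the cohomology of every $\cA(N)$. As a consequence, a synthetic homotopy class of $\tmf$ in positive stem has a power in the Hurewicz image if and only if its modular form is zero.
\end{abstract}

\maketitle

\section{Introduction}

Nishida's theorem \cite{Nis73} says that every element of positive degree in the stable homotopy groups of spheres is nilpotent. The Adams $\E_2$-page $\Ext_{\cA}:=\Ext^{*,*}_{\cA}(\bF_p,\bF_p)$ behaves very differently. At $p=2$ it contains the non-nilpotent class $g$, the Mahowald--Tangora wedge \cite{MT68}, and infinitely many further non-nilpotent families found by Palmieri \cite{Pal99}.

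\bigskip

Pstr\k{a}gowski's $\h\bF_p$-synthetic spectra \cite{Pst23} place the two rings in one family. Write $\bS$ for the $p$-complete sphere and $\nu$ for the synthetic analogue functor. The ring $\pi_{*,*}\nu\bS$ has an element $\tau$ whose inversion gives $\pi_*\bS$, and the cofiber of $\tau$ has homotopy ring $\Ext_{\cA}$. Burklund, Isaksen and Xu \cite{BIX24} study $\pi_{*,*}\nu\bS$ stem by stem at $p=2$. Marek \cite{Mar22} computed the synthetic homotopy groups of $\tmf:=\tmf^\wedge_2$, with the aim of understanding $\pi_{*,*}\nu\bS$ and the Hurewicz map
\[
\pi_{*,*}\nu\bS\longrightarrow\pi_{*,*}\nu\tmf .
\]
After inverting $\tau$, the image of this map is known by work of Behrens, Mahowald and Quigley \cite{BMQ23}. That localization forgets all high powers of classes in positive stems, such as the non-zero powers of $\kappabar$. In this paper, we determine both the ring and the image up to powers, in all stems at once.

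\bigskip

In Section~\ref{overview}, we collect the facts that we need about synthetic spectra and about the cohomology of $\cA$.

\bigskip

In Section~\ref{nilsection}, we prove a nilpotence theorem for classes on an Adams $\E_2$-page. The classes are not assumed to survive to homotopy, and the prime is arbitrary.

\begin{theorem}[\ref{nilthm}]
Let $R$ be a bounded below $p$-complete ring spectrum of finite type. If a central class in $\E_2(R)$ has nilpotent image in $\E_2(\BP\wedge R)$, then some power of it is a boundary in the Adams spectral sequence of $R$.
\end{theorem}

For the sphere, this gives the synthetic form of Nishida's theorem:

\begin{theorem}[\ref{spherethm}]\label{introsphere}
Every class of positive stem in $\Ext_\cA$ has a $p^m$-th power which lifts to a $\tau$-power torsion class in $\pi_{*,*}\nu\bS$. Two classes in $\pi_{k,w}\nu\bS$, $k>0$, with the same image in $\Ext_\cA$ have equal $p^m$-th powers for large $m$.
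\end{theorem}

Now let $p=2$. Palmieri proved that $\Ext_\cA$ is $F$-isomorphic to the ring of invariant functions on a union $V$ of infinite-dimensional affine spaces, under a pro-unipotent group $G$. He found some invariants, several of them by computer, and left the ring unidentified \cite[Section 2]{Pal99}. Call a point of $V$ \emph{regular} if it lies on only one of the affine spaces, and \emph{singular} otherwise. In Section~\ref{specsection}, we determine the spectrum of the ring:

\begin{theorem}[\ref{specthm}]\label{introspec}
For every algebraically closed field $k$ of characteristic $2$, the ring maps $\Ext_\cA\to k$ other than the augmentation correspond bijectively to the $G(k)$-orbits of regular points of $V(k)$.
\end{theorem}

In Section~\ref{hursection}, we turn to the image. A class in $\Ext_{\cA(N)}$ defines a function on a finite-dimensional subvariety $L_N\subset V$. The following is an analogue of the Cartan--Eilenberg stable elements theorem:

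\begin{theorem}[\ref{stablethm}]\label{introstable}
A class of positive filtration in $\Ext_{\cA(N)}$ has a $2^m$-th power in the image of $\Ext_\cA$ if and only if its function vanishes at the singular points of $L_N$ and takes equal values at points of $L_N$ in the same orbit.
\end{theorem}

The case $N=2$, combined with Theorem~\ref{introsphere}, settles the question for $\tmf$:

\begin{theorem}[\ref{tmfthm}]
A class $x\in\pi_{k,w}\nu\tmf$ with $k>0$ has a power in the image of $\pi_{*,*}\nu\bS$ if and only if the modular form associated to $x$ is zero.
\end{theorem}

For example, let $B\in\pi_{8,12}\nu\tmf$ and $M\in\pi_{192,224}\nu\tmf$ be the periodicity classes of \cite{Mar22}. For all $a,c\geq 0$, the class $\kappabar B^aM^c$ is non-nilpotent and has a power which comes from the sphere.

\bigskip

Section~\ref{nilsection} rests on the nilpotence theorem \cite{DHS88}, on J.~Smith's method of building finite complexes from idempotents \cite[Appendix C]{Rav92}, and on the idea of transporting a vanishing line from such a complex to the sphere \cite{HPS99,BHS23}. Palmieri combined that idea with the survival of high powers in an algebraic spectral sequence \cite{Pal99}, and we follow the same strategy. The main new ingredient in Theorems~\ref{introspec} and \ref{introstable} is Proposition~\ref{boundedprop}: over a valued field, a regular point at which all invariants are bounded can be moved to a point with bounded coordinates. For reductive groups this is a familiar principle of geometric invariant theory, but that theory does not apply to $G$.

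Our exponents are not explicit, and the results give no information about nilpotent classes. In particular, we do not determine the Hurewicz image element by element.

\section{Overview of Synthetic Spectra and Quillen Stratification}\label{overview}

In this section, we state the known results on which the paper depends. Homology has coefficients in $\bF_p$, and $\E_r(X)$ is the $\h\bF_p$-Adams spectral sequence of $X$. We use the grading of \cite{Mar22}, so that $\pi_{k,w}$ has stem $k$ and filtration $w-k$, and $\tau\in\pi_{0,-1}$.

\begin{theorem}[{\cite[Section 4]{Pst23}, \cite[Section 9]{BHS23}, \cite[Section 7]{BX25}}]\label{synfacts}
The following hold in $\h\bF_p$-synthetic spectra.
\begin{enumerate}
\item The functor $\nu$ is symmetric monoidal. It preserves cofiber sequences which are short exact on homology.
\item There are multiplicative isomorphisms
\[
\pi_{k,w}(\nu X\otimes C\tau)\cong\E_2^{w-k,w}(X),\qquad
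(\pi_{k,*}\nu X)[\tau^{-1}]\cong(\pi_kX)[\tau^{\pm1}].
\]
The integer $p$ is divisible by $\tau$.
\item The cofibers $C\tau^j$ form a tower of commutative algebras. For $i<j$ there is a cofiber sequence of $C\tau^j$-modules
\[
\Sigma^{0,-i}C\tau\to C\tau^{i+1}\to C\tau^i .
\]
Its first map sends $1$ to $\tau^i$, and its boundary map is the composite $C\tau^i\to\bS^{1,-i}\to\Sigma^{1,-i}C\tau$.
\item Let $X$ be bounded below, $p$-complete and of finite type. A class in $\E_2(X)$ lifts to $\nu X\otimes C\tau^j$ if and only if $d_2,\dots,d_j$ vanish on it. If $\tau^ry=0$ in $\pi_{*,*}\nu X$, then the image of $y$ in $\E_2(X)$ is a permanent cycle which is zero in $\E_{r+2}(X)$.
\end{enumerate}
\end{theorem}

For $x\in\pi_{k,w}\nu X$, we write $\bar x\in\E_2(X)$ for its reduction and $x^{\cl}\in\pi_kX$ for its image after inverting $\tau$.

\bigskip

A map of commutative $\bF_p$-algebras is an \emph{$F$-isomorphism} if every element of its kernel is nilpotent and every element of its target has a $p^m$-th power in the image. At $p=2$, the maximal elementary sub-Hopf algebras of $\cA$ are the exterior algebras $\cE_n$ on the $P^s_t$ with $s<n\leq t$, for $n\geq1$. Their cohomology rings are
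\[
\Lambda_n=\bF_2[h_{ts}\mid 0\leq s<n\leq t].
\]

\begin{theorem}[{\cite[Theorems 1.2 and 1.3, Section 2]{Pal99}}]\label{palmieri}
Let $p=2$, and give
\[
\Lambda=\bF_2[h_{ts}\mid 0\le s<t]/(h_{ts}h_{vu}\mid u\geq t)
\]
the multiplicative $\cA_*$-coaction
\[
h_{ts}\longmapsto\sum_{j\geq0}\ \sum_{i=j+s+1}^{t-j}\zeta_j^{2^s}\xi_{t-i-j}^{2^{i+j+s}}\otimes h_{i,j+s},
\]
where $\zeta_j$ is the conjugate of $\xi_j$. Let $I\subset\Lambda$ be the ring of invariants. Restriction to the $\cE_n$ defines an $F$-isomorphism $\Ext_\cA\to I$.
\end{theorem}

\begin{theorem}[\cite{Wil81}]\label{wilkerson}
Let $p=2$. A class in $\Ext_{\cA(N)}$ which restricts to zero on every $\cE_n\cap\cA(N)$ is nilpotent.
\end{theorem}

\section{Nilpotence in the Adams Spectral Sequence}\label{nilsection}

In this section, $p$ is any prime and all spectra are $p$-local. Ring spectra need only be homotopy associative, and centrality is meant in the graded sense. We will prove the following:

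\begin{theorem}\label{nilthm}
Let $R$ be a bounded below $p$-complete ring spectrum of finite type. Let $z\in\E_2^{s,t}(R)$ be central, with nilpotent image in $\E_2(\BP\wedge R)$. Then there are integers $m,r$ and a class $y\in\pi_{*,*}\nu R$ with
\[
\bar y=z^{p^m}\qquad\text{and}\qquad\tau^ry=0 .
\]
In particular, $z^{p^m}$ is a permanent cycle which is zero in $\E_{r+2}(R)$.
\end{theorem}

\subsection{Even complexes}

Let $P_*=H_*\BP=\bF_p[t_1,t_2,\dots]\subset\cA_*$, where $|t_i|=2(p^i-1)$. Consider its finite quotient Hopf algebras
\[
P\langle n\rangle_*=P_*/(t_1^{p^n},t_2^{p^{n-1}},\dots,t_n^p,t_{n+1},\dots).
\]
The homology of a spectrum with only even cells is a $P_*$-comodule. The next lemma is a version of Smith's construction, and we include a proof for convenience.

\begin{lemma}\label{smithlemma}
For every $n\geq1$ there is a finite $p$-local spectrum $Y$ whose homology is non-zero, concentrated in even degrees, and injective over $P\langle n\rangle_*$.
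\end{lemma}

\begin{proof}
Let $d=p^n$ and $U=\widetilde H_*(\mathbb{CP}^{d})$. The matrix coefficients of the coaction on $U$ generate $P\langle n\rangle_*$, and the $p^n$-th power of any element of the augmentation ideal of $P\langle n\rangle_*$ is zero. So $\operatorname{Spec}P\langle n\rangle_*$ is a closed subgroup scheme of the $n$-th Frobenius kernel of $\GL(U)$.

Over $\overline{\bF}_p$, the Steinberg module of highest weight $\lambda=(p^n-1)(d-1,\dots,1,0)$ is a tilting module and is injective over this Frobenius kernel \cite[II.3.18, II.10.2]{Jan03}. It is therefore injective over $P\langle n\rangle_*$. The indecomposable summands of $U^{\otimes k}$ are the tilting modules indexed by the $p$-regular partitions of $k$ with at most $d$ parts, and they are cut out by idempotents of the group algebra of $\Sigma_k$ \cite[Section 4]{Erd94}. The parts of $\lambda$ are distinct, so the Steinberg module is one of these summands for $k=|\lambda|$.

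Since $\bF_p$ and $\mathbb{Q}$ are splitting fields for $\Sigma_k$, the idempotent may be taken to be the reduction of an idempotent of $\bZ_{(p)}[\Sigma_k]$ \cite[Section 30]{CR81}. Let $Y$ be the corresponding summand of $\Sigma^\infty(\mathbb{CP}^d)^{\wedge k}$.
\end{proof}

\begin{lemma}\label{linelemma}
Let $L$ be a $P_*$-comodule which is zero below degree $c$ and injective over $P\langle n\rangle_*$. Put $d_n=2(p-1)p^n$. Then $\Ext^{a,t}_{P_*}(\bF_p,L)=0$ for $t<ad_n+c$.
\end{lemma}

\begin{proof}
This is clear for $a=0$. Let $D=P_*\,\square_{P\langle n\rangle_*}\bF_p$, so that $D/\bF_p$ is zero below degree $d_n$. The comodule $D\otimes L\cong P_*\,\square_{P\langle n\rangle_*}L$ is injective over $P_*$. Hence $\Ext^a(\bF_p,L)$ is a quotient of $\Ext^{a-1}(\bF_p,(D/\bF_p)\otimes L)$ for $a\geq1$. Now $(D/\bF_p)\otimes L$ is injective over $P\langle n\rangle_*$ and zero below degree $c+d_n$, so induction on $a$ finishes the proof.
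\end{proof}

\begin{lemma}\label{locnillemma}
Suppose that $z\in\E_2^{s,t}(R)$ maps to zero in $\E_2(\BP\wedge R)$. Choose $n$ with $d_n>t$, and choose $Y$ as in Lemma~\ref{smithlemma}. Then, for every finite spectrum $W$, each element of $\E_2(R\wedge Y\wedge W)$ is killed by a power of $z$.
\end{lemma}

\begin{proof}
Let $E_*=\cA_*\otimes_{P_*}\bF_p$. We use the Cartan--Eilenberg spectral sequence \cite[A1.3]{Rav86}
\[
\Ext^a_{P_*}\bigl(\bF_p,\Ext^b_{E_*}(\bF_p,H_*X)\bigr)\Longrightarrow\E_2^{a+b}(X),
\]
which is compatible with products. For $X=R$, its edge map is the map to $\Ext_{E_*}(\bF_p,H_*R)=\E_2(\BP\wedge R)$. So $z$ has filtration $a\geq1$.

For $X=R\wedge Y\wedge W$, evenness of $H_*Y$ gives
\[
\Ext^b_{E_*}(\bF_p,H_*X)\cong H_*Y\otimes\Ext^b_{E_*}(\bF_p,H_*(R\wedge W)).
\]
This comodule is injective over $P\langle n\rangle_*$, and it vanishes below an internal degree $c$ which does not depend on $b$. If $e\in\E_2(X)$ has internal degree $t_0$, then $z^Ne$ has filtration at least $N$ and internal degree $Nt+t_0$. By Lemma~\ref{linelemma}, it is zero as soon as $Nt+t_0<Nd_n+c$.
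\end{proof}

\subsection{Powers are boundaries}

\begin{proof}[Proof of Theorem~\ref{nilthm}]
If $p$ and the stem of $z$ are both odd, then $z^2=0$ and there is nothing to prove. Otherwise, replace $z$ by a $p$-power so that its image in $\E_2(\BP\wedge R)$ is zero. Choose $Y$ as in Lemma~\ref{locnillemma}.

We first find $r$. The evaluation map $Y\wedge DY\to S^0$ is surjective on homology and on $\MU$-homology. If $K$ is its fiber, we get a cofiber sequence
\[
\nu(Y\wedge DY)\to\bS^{0,0}\xrightarrow{\,u\,}C,\qquad C=\Sigma\nu K,
\]
and $\MU\wedge u^{\cl}$ is null. By \cite[Theorem 1]{DHS88}, a map out of a finite spectrum which is null after smashing with $\MU$ has a null smash power. So there are $l,r\geq1$ with $\tau^ru^{\otimes l}=0$. Let $Z$ be the fiber of $u^{\otimes l}\colon\bS^{0,0}\to C^{\otimes l}$. Then $\tau^r$ lifts to a class $\iota\in\pi_{0,-r}Z$. Moreover, $Z$ has a finite filtration with quotients $\nu(Y\wedge DY)\otimes C^{\otimes i}$, and each of these is a shift of $\nu(Y\wedge W)$ for a finite $W$.

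\bigskip

Put $R_j=\nu R\otimes C\tau^j$. A power of $z$ is central on every page to which it survives, so the Leibniz rule shows inductively that $d_2,\dots,d_{r+1}$ vanish on $z^{p^r}$. Choose a lift $\tilde z\in\pi_{*,*}R_{r+1}$ of $z^{p^r}$.

Left multiplication by $\tilde z$ acts on $\pi_{*,*}(\nu R\otimes T)$, naturally in the $C\tau^{r+1}$-module $T$. The modules $T$ for which this action is locally nilpotent are closed under shifts and extensions. They include $C\tau\otimes\nu(Y\wedge W)$ by Lemma~\ref{locnillemma}, so they include $C\tau^{r+1}\otimes Z$ by Theorem~\ref{synfacts}(3). Thus $\tilde z^{N}$ kills the image of $\iota$ in $\pi_{*,*}(R_{r+1}\otimes Z)$, for some power $N$ of $p$. It follows that
\[
\tau^r\tilde z^N=0\in\pi_{*,*}R_{r+1}.
\]

By Theorem~\ref{synfacts}(3), this says that $z^{Np^r}\in\pi_{*,*}R_1$ is in the kernel of $\Sigma^{0,-r}R_1\to R_{r+1}$. It is therefore the image of a class $e$ under the boundary map
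\[
R_r\to\Sigma^{1,-r}\nu R\to\Sigma^{1,-r}R_1 .
\]
The image $y$ of $e$ in $\pi_{*,*}\nu R$ satisfies $\tau^ry=0$ and $\bar y=z^{Np^r}$.
\end{proof}

\subsection{The synthetic sphere}

\begin{lemma}\label{powerlemma}
Let $R$ be a commutative ring spectrum and let $x,x'\in\pi_{k,w}\nu R$. Suppose that $\bar x=\bar x'$, and that $x^{\cl}$ and $x'^{\cl}$ are nilpotent torsion elements. Then $x^{p^m}=x'^{p^m}$ for all large $m$.
\end{lemma}

\begin{proof}
If $p$ and $k$ are odd, both squares are zero. If $p=2$, replace the classes by their squares. We may then assume that $x$ and $x'$ commute. Write $x'-x=\tau e$. The class $e^{\cl}$ is nilpotent and torsion, so some power of $e$ and some multiple $p^ae$ are $\tau$-power torsion. Hence $\tau e$ is nilpotent. It is also killed by a power of $p$, because $\tau$ divides $p$. The binomial theorem now gives $(x+\tau e)^{p^m}=x^{p^m}$ for large $m$.
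\end{proof}

\begin{theorem}\label{spherethm}
Let $p$ be any prime.
\begin{enumerate}
\item For every $z\in\Ext^{s,t}_\cA$ with $t-s>0$, some $z^{p^m}$ is the reduction of a $\tau$-power torsion class in $\pi_{*,*}\nu\bS$.
\item If $x,x'\in\pi_{k,w}\nu\bS$ with $k>0$ and $\bar x=\bar x'$, then $x^{p^m}=x'^{p^m}$ for large $m$. In particular, $x$ is nilpotent if and only if $\bar x$ is.
\end{enumerate}
\end{theorem}

\begin{proof}
Each positive stem of $\Ext_\cA$ is finite \cite{Ada66,Liu63}, so $z$ is killed by a power of the class detecting $p$. That class maps to $v_0$ in the domain $\E_2(\BP)=\bF_p[v_0,v_1,\dots]$. So $z$ maps to zero, and Theorem~\ref{nilthm} gives (1). Part (2) follows from Lemma~\ref{powerlemma} and Nishida's theorem.
\end{proof}

\section{The Synthetic Sphere Modulo Nilpotents}\label{specsection}

From now on $p=2$. By Theorems~\ref{spherethm} and \ref{palmieri}, the positive stems of $\pi_{*,*}\nu\bS$ are described up to powers by the ring $I$. In this section, we determine the spectrum of $I$.

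All fields in Sections~\ref{specsection} and \ref{hursection} are algebraically closed extensions of $\overline{\bF}_2$. In the proofs we extend scalars in $\Lambda$, $\Lambda_n$, $I$ and $\cA_*$ to $\overline{\bF}_2$, without changing the notation. This commutes with taking invariants.

\subsection{Points and orbits}

Let $V=\operatorname{Spec}\Lambda$ and $V_n=\operatorname{Spec}\Lambda_n$, so that $V(k)=\bigcup_nV_n(k)$. Let $k[[F]]$ be the twisted power series ring, in which $Fc=c^2F$ for $c\in k$. We regard a point of $V(k)$ as a matrix $X=(x_{s,m})_{s,m\geq0}$ with $x_{s,s+t}=h_{ts}(X)$ and all other entries zero. We write its rows as series
\[
X_s=\sum_mx_{s,m}F^m .
\]
Then $X\in V_n(k)$ means that $X_s=0$ for $s\geq n$, and that $x_{s,m}=0$ for $m<s+n$.

Let $G(k)$ be the group of series $\gamma=1+\xi_1F+\xi_2F^2+\cdots$, and write $\gamma^{-1}=\sum\zeta_jF^j$. The coaction of Theorem~\ref{palmieri} is the right action
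\begin{equation}\label{action}
(X^\gamma)_s=\Bigl(\sum_j\zeta_j^{2^s}X_{s+j}\Bigr)\gamma .
\end{equation}
Equivalently, $X^\gamma=M_\gamma^{-1}XM_\gamma$, where $M_\gamma$ is the matrix whose $s$-th row is $F^s\gamma$. The action preserves each $V_n$. Let $I_n\subset\Lambda_n$ be the ring of invariants. It contains $h_{n,s}$ for all $s<n$.

\begin{definition}
A point of $V(k)$ is \emph{regular of level $n$} if it lies in $V_n(k)$ and in no other $V_m(k)$. Equivalently, it lies in $V_n(k)$, its row $X_{n-1}$ is non-zero, and some $h_{n,s}(X)$ is non-zero. A point which is not regular of any level is \emph{singular}.
\end{definition}

A point $X\in V(k)$ gives a ring map $\mathrm{ev}_X\colon\Ext_\cA\to I\to k$, which depends only on the orbit of $X$. The rest of this section proves the following:

\begin{theorem}\label{specthm}
If $X$ is singular, then $\mathrm{ev}_X$ is the augmentation. The assignment $X\mapsto\mathrm{ev}_X$ is a bijection from the set of $G(k)$-orbits of regular points to the set of all other ring maps $\Ext_\cA\to k$.
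\end{theorem}

\begin{lemma}\label{singlemma}
If $X$ is singular, then $f(X)=f(0)$ for every $f\in I$.
\end{lemma}

\begin{proof}
The point $X$ lies in $V_n\cap V_{n+1}$ for some $n$. So $X_s=X'_sF$ for a point $X'\in V_n(k)$. For $\epsilon\in k$, let $X(\epsilon)\in V_n(k)$ have rows $X'_s(\epsilon+F)$. Then $X(0)=X$. For $\epsilon\neq0$, define $\gamma$ by $\gamma^{-1}=1+\epsilon^{-1}F$. By \eqref{action}, the entries of $X(\epsilon)^\gamma$ are
\[
x'_{s,m}\epsilon^{2^m}+x'_{s+1,m}\epsilon^{2^m-2^s}\qquad(m>s).
\]
These are the entries of a polynomial family $X''(\epsilon)$ with $X''(0)=0$. The polynomials $f(X(\epsilon))$ and $f(X''(\epsilon))$ agree for $\epsilon\neq0$, so they agree at $\epsilon=0$.
\end{proof}

\subsection{Slices}

Fix $0\le\sigma<n$ and put $a=h_{n,\sigma}\in I_n$. Define
\[
S=S_{n,\sigma}=\{Y\in V_n\mid a(Y)\neq0,\ Y_\sigma=a(Y)F^{\sigma+n}\}.
\]
Its coordinate ring $\cO(S)$ is a polynomial ring with one variable inverted, and $\cO(S\times G)=\cO(S)\otimes\cA_*$ is a domain. The map
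\[
\pi\colon S\times G\to V_n,\qquad\pi(Y,\delta)=Y^\delta,
\]
is equivariant for right translation on $G$.

\begin{lemma}\label{slicelemma}
\leavevmode
\begin{enumerate}
\item The map $\pi$ has finite fibers and image $\{a\neq0\}$. It makes $\cO(S\times G)$ an integral extension of $\Lambda_n[1/a]$.
\item Let $y\in\cO(S)$. The minimal polynomial $\mu_y$ of $y$ over the fraction field of $\Lambda_n$ has coefficients in $I_n[1/a]$. They lie in $I_n$ if $y$ is integral over $\Lambda_n$.
\item If $a(X)\neq0$, the roots of $\mu_y$ specialized at $X$ are the values of $y$ at the points of $S$ in the orbit of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a(X)\neq0$ and $\delta=\sum\delta_jF^j\in G(k)$. By \eqref{action}, the point $X^{\delta^{-1}}$ lies in $S$ exactly when
\begin{equation}\label{sliceeq}
\sum_{j<n}\delta_j^{2^\sigma}X_{\sigma+j}=aF^{\sigma+n}\delta .
\end{equation}
In coefficients, this reads
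\[
a\,\delta_i^{2^{\sigma+n}}=\sum_{j\leq\min(i,n-1)}\delta_j^{2^\sigma}x_{\sigma+j,\sigma+n+i}\qquad(i\geq1).
\]
After division by $a$, the $i$-th equation is monic in $\delta_i$ and involves no later coefficient of $\delta$. For $i\geq n$ it has a unique solution. Since $Y=X^{\delta^{-1}}$, this proves (1).

The rings $\Lambda_n$ and $\Lambda_n[1/a]$ are normal, so $\mu_y$ has coefficients in $\Lambda_n[1/a]$, and in $\Lambda_n$ when $y$ is integral over it. The group $G(\overline{\bF}_2)$ fixes $y$, so it fixes $\mu_y$. This proves (2).

Finally, $\Lambda_n[1/a][y]\cong\Lambda_n[1/a][T]/(\mu_y)$, and every map from this ring to $k$ extends over the integral extension $\cO(S\times G)$. This proves (3).
\end{proof}

\begin{lemma}\label{blemma}
For $\sigma<n$ and $l\geq2n-1$, there is an invariant $b=b_{n,\sigma,l}\in I$ with the following properties.
\begin{enumerate}
\item It vanishes on $V_m$ for $m\neq n$, and its restriction to $V_n$ lies in $aI_n$. Every element of $bI_n$ extends by zero to an element of $I$.
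\item It is non-zero at $X\in V_n(k)$ if $a(X)\neq0$ and the first non-zero entry of $X_{n-1}$ is in column $l$.
\item The ring $\cO(S)[1/b]$ is an integral extension of $I[1/b]=I_n[1/b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\cO(S)$ be the entry in position $(n-1,l)$. Let $b$ be the constant term of $\mu_y$, multiplied by a power of $a$ large enough that $b\in aI_n$. On $V_n$ we have $(X^\gamma)_{n-1}=X_{n-1}\gamma$. So Lemma~\ref{slicelemma}(3) gives (2), and it also shows that $b$ vanishes wherever $X_{n-1}=0$.

It follows that every monomial of an element of $bI_n$ is divisible by $h_{n,\sigma}$ and by some $h_{t,n-1}$. The same polynomial, read in $\Lambda$, vanishes on $V_m$ for $m\neq n$, and so it is invariant on all of $V$. This proves (1). Part (3) follows from (1) and Lemma~\ref{slicelemma}.
\end{proof}

\begin{lemma}\label{seplemma}
Let $X,X'\in V(k)$ with $X$ regular. If $f(X)=f(X')$ for all $f\in I$, then $X'$ lies in the orbit of $X$.
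\end{lemma}

\begin{proof}
Choose $b=b_{n,\sigma,l}$ with $b(X)\neq0$. Then $b(X')\neq0$, so $X'\in V_n(k)$, and the two points agree on $I_n[1/b]$. By Lemma~\ref{slicelemma}, their orbits meet $S(k)$ in non-empty finite sets, and each $y\in\cO(S)$ takes the same set of values on these two sets. As $\overline{\bF}_2$ is infinite, some linear form $y$ is injective on their union. So the two sets coincide.
\end{proof}

\subsection{Bounded representatives}

A \emph{valued field} is a field with a non-archimedean real absolute value. A point of $V$ over a valued field is \emph{bounded} if all of its entries have absolute value at most $1$.

\begin{proposition}\label{boundedprop}
Let $K$ be a valued field, and let $X\in V(K)$ be a regular point with $|f(X)|\leq1$ for all $f\in I$. Then there are a valued extension $K'$ of $K$ and an element $\gamma\in G(K')$ such that $X^\gamma$ is bounded.
\end{proposition}

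\begin{proof}
Choose $b=b_{n,\sigma,l}$ with $b(X)\neq0$. After moving $X$ in its orbit, we may assume that $X\in S(K)$. For $f\in I_n$ we have $|f(X)^Nb(X)|\leq1$ for all $N$, and so $|f(X)|\leq1$.

Let $\Gamma$ be the integral closure of $\Lambda_n$ in the perfect closure of $\cO(S\times G)$. Let $\mathbf X=Y^\delta$ be the universal point over $S\times G$; its entries lie in $\Lambda_n$. A \emph{covariant} is a series $\Omega=\sum_{j\geq0}\omega_jF^j$ with coefficients in $\Gamma$ such that
\[
\Omega(Y,\delta\gamma)=\Omega(Y,\delta)\gamma\qquad\text{for all }\gamma\in G .
\]
Covariants are closed under sums, and under left multiplication by $F$ and by invariant elements of $\Gamma$. If $\omega_j=0$ for $j<m$, then $\omega_m$ is invariant, and $F^{-m}\Omega$ is a covariant with constant term $\omega_m^{1/2^m}$.

The constant term of a covariant is a function of $Y$ alone, and it is integral over $I_n$ by Lemma~\ref{slicelemma}(2). Therefore
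\[
Q=\sup\{\,|\omega_0(X)| : \Omega\text{ is a covariant}\,\}
\]
is at most $1$. To see that $Q>0$, choose $C$ with $a^C\delta_j^{2^\sigma}\in\Gamma$ for all $j<n$. By \eqref{sliceeq}, the series $a^{C+1}F^{\sigma+n}\delta$ is a covariant. Its shift by $F^{-\sigma-n}$ has a power of $a$ as its constant term.

\bigskip

We now show that a covariant which nearly attains $Q$ moves $X$ to a nearly bounded point. Let $\Omega$ be a covariant whose constant term $q$ is non-zero at $X$. Where $q\neq0$, define $\gamma$ by $\Omega=q\gamma^{-1}$, and put $Z=\mathbf X^\gamma$, with entries $z_{s,m}$. Fix $s<n$. For $m\geq s+n$, put
\[
e_m=2^m-2^{s+n}+2^s,\qquad
\Theta_m=q^{e_m}\sum_{i\geq m}z_{s,i}F^i\gamma^{-1},\qquad
\theta_m=q^{e_m}z_{s,m}.
\]
The series $\Theta_m$ begins with $\theta_mF^m$. We claim that it is a covariant.

For $m=s+n$, formula \eqref{action} gives
\[
\Theta_{s+n}=q^{2^s}Z_s\gamma^{-1}=\sum_j\omega_j^{2^s}\mathbf X_{s+j}.
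\]
This is the product of the row vector $F^s\Omega$ with the matrix $\mathbf X$. Its coefficients lie in $\Gamma$, and it is a covariant because $G$ acts on $\mathbf X$ by conjugation. The inductive step is the identity
\[
\Theta_{m+1}=q^{2^m}\Theta_m+\theta_mF^m\Omega ,
\]
which holds because $F^m\Omega=q^{2^m}F^m\gamma^{-1}$ and $e_{m+1}=e_m+2^m$. This proves the claim.

Now evaluate at $(X,1)\in S\times G$. Applying the definition of $Q$ to $F^{-m}\Theta_m$ gives $|\theta_m|\leq Q^{2^m}$. Since $e_m\leq2^m$ and $|q|\leq1$, the entries of $X^\gamma$ satisfy
\begin{equation}\label{nearlybounded}
|z_{s,m}|\leq(Q/|q|)^{2^m}.
\end{equation}

\bigskip

Choose covariants $\Omega_1,\Omega_2,\dots$ with $|q|$ tending to $Q$, and let $\gamma_1,\gamma_2,\dots\in G(K)$ be the resulting elements. The row $X_{n-1}$ is non-zero, so the equation $X_{n-1}\gamma_i=(X^{\gamma_i})_{n-1}$ can be solved successively for the coefficients of $\gamma_i$. By \eqref{nearlybounded}, each fixed coefficient of $\gamma_i$ is then bounded as $i$ varies.

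Fix a non-principal ultrafilter on the positive integers. The bounded sequences in $K$, modulo those which tend to zero along the ultrafilter, form a valued extension of $K$. Let $K'$ be its algebraic closure. The $\gamma_i$ define an element $\gamma\in G(K')$, and $X^\gamma$ is bounded by \eqref{nearlybounded}.
\end{proof}

\begin{remark}\label{coarsening}
We will pass from general valuation rings to valued fields in the following standard way. Let $O$ be a valuation ring of $K$, and let $\varpi\neq0$ lie in its maximal ideal. Then $O_1=O[1/\varpi]$ is a valuation ring whose maximal ideal $\mathfrak m_1$ is contained in $O$. Its residue field $K_1$ has the valuation ring $\overline O=O/\mathfrak m_1$, which has the same residue field as $O$. The radical of $\varpi\overline O$ is the smallest non-zero prime of $\overline O$. Localizing there makes $K_1$ a valued field in which $|\varpi|<1$ and all elements of $\overline O$ have absolute value at most $1$.
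\end{remark}

\subsection{The spectrum}

\begin{proof}[Proof of Theorem~\ref{specthm}]
An $F$-isomorphism induces a bijection on ring maps to $k$, so we may work with $I$. Lemmas~\ref{singlemma} and \ref{seplemma} give the first assertion and injectivity, and they show that a regular point does not give the augmentation.

Let $\varphi\colon I\to k$ be non-zero on a homogeneous element $f$ of positive filtration. It is enough to show that $\varphi(b)\neq0$ for one of the invariants $b$ of Lemma~\ref{blemma}. Indeed, $\varphi$ then extends over $\cO(S)[1/b]$, so it is evaluation at a point of $S(k)$, and this point is regular by Lemma~\ref{singlemma}.

Suppose that $\varphi$ kills every $b$. Its kernel contains a minimal prime of $I$, and a minimal prime of $I$ is the contraction of a prime of $\Lambda$. So there are a point $X\in V(K)$ and a valuation ring $O$ of $K$ which contains the values of $I$ at $X$ and has center $\ker\varphi$. The element $f(X)$ is a unit of $O$, so $X$ is regular, say of level $n$.

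Suppose that $f$ involves only entries in columns at most $N$, and let $\mathcal B$ be the finite set of $b_{n,\sigma,l}$ with $l\leq N$. If $X'$ is a point of $V_n$ with $f(X')\neq0$, then $X'$ remains regular when its columns beyond $N$ are set to zero, by Lemma~\ref{singlemma}. Lemma~\ref{blemma}(2) therefore gives
\begin{equation}\label{cover}
X'\in V_n\text{ and }f(X')\neq0\quad\Longrightarrow\quad b(X')\neq0\text{ for some }b\in\mathcal B .
\end{equation}
Choose $b\in\mathcal B$ such that $\varpi=b(X)$ divides, in $O$, the values at $X$ of all members of $\mathcal B$. Then $\varpi$ is a non-zero non-unit, and we use the notation of Remark~\ref{coarsening}.

Move $X$ into the slice belonging to $b$. By Lemma~\ref{blemma}(3), its entries then lie in $O_1$. Let $X_1\in V_n(K_1)$ be its reduction. At $X_1$, all invariants have absolute value at most $1$, the invariant $f$ has absolute value $1$, and all members of $\mathcal B$ have absolute value less than $1$. In particular, $X_1$ is regular. By Proposition~\ref{boundedprop}, its orbit contains a bounded point over some valued extension. The reduction of that point modulo the maximal ideal contradicts \eqref{cover}.
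\end{proof}

\section{The Synthetic Hurewicz Image}\label{hursection}

In this section, we determine up to powers the image of $\Ext_\cA$ in each $\Ext_{\cA(N)}$, and then lift the case $N=2$ to homotopy.

\subsection{\texorpdfstring{The image in $\Ext_{\cA(N)}$}{The image in Ext over A(N)}}

The operation $P^s_t$ lies in $\cA(N)$ exactly when $s+t\leq N+1$. Let $L_N\subset V$ consist of the matrices which vanish beyond column $N+1$. It is a finite union of finite-dimensional coordinate subspaces. The restrictions of a class $x\in\Ext_{\cA(N)}$ to the algebras $\cE_n\cap\cA(N)$ assemble to a polynomial function $\hat x\in\cO(L_N)$.

\begin{definition}
A function in $\cO(L_N)$ is \emph{stable} if, over every field, it is constant on the singular points of $L_N$ and takes equal values at any two points of $L_N$ in the same orbit.
\end{definition}

The origin is singular, so for a homogeneous function of positive filtration the first condition says that it vanishes at the singular points.

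\begin{theorem}\label{stablethm}
Let $x\in\Ext^{s,t}_{\cA(N)}$. Some $x^{2^m}$ lies in the image of $\Ext_\cA$ if and only if $\hat x$ is stable.
\end{theorem}

The rows of a point $X\in L_N(K)$ lie in the twisted polynomial ring $K[F]$. The \emph{degree} of $X\neq0$ is its last non-zero column. By Euclidean division and because $K$ is perfect, the left ideal generated by the rows has a generator $F^e\gamma^{-1}$, where $\gamma^{-1}\in G(K)$ is a polynomial. We call $X$ \emph{reduced} if $\gamma=1$. If $X$ is not reduced, then \eqref{action} shows that $X^\gamma$ is a point of $L_N(K)$ of smaller degree.

The next lemma is modeled on Fatou's lemma about rational functions with integral Taylor coefficients.

\begin{lemma}\label{fatoulemma}
Let $K$ be a valued field, and let $X\in L_N(K)$ be regular and reduced. If $|f(X)|\leq1$ for all $f\in I$, then $X$ is bounded.
\end{lemma}

\begin{proof}
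By Proposition~\ref{boundedprop}, after extending $K$ there is $\gamma=\sum\xi_iF^i$ with $X^\gamma$ bounded. Let $Y=M_\gamma^{-1}X$, with entries $y_{s,m}$. The rows $Y_s$ are polynomials which generate the same left ideal as the rows of $X$, and $Y_s\gamma=(X^\gamma)_s$. Write $F^e=\sum A_sY_s$ with $A_s\in K[F]$. Then $F^e\gamma=\sum A_s(X^\gamma)_s$, so
\[
\rho=\sup_i|\xi_i|
\]
is finite. Also $\rho\geq1$, since $\xi_0=1$.

For a series $A=\sum c_mF^m$, put $\|A\|_r=\sup_m|c_m|r^{2^m}$. Fix $0<r<1$ and a non-zero row $Y_s$, and put $R=\|\gamma\|_r$. Let $i$ and $m$ be the largest indices which attain $\|\gamma\|_r$ and $\|Y_s\|_R$. In the coefficient of $F^{m+i}$ in $Y_s\gamma$, the term $y_{s,m}\xi_i^{2^m}$ is strictly larger than all the others. Therefore
\[
\|Y_s\|_R\leq\|Y_s\gamma\|_r\leq1 .
\]
As $r$ tends to $1$, the number $R$ tends to $\rho$. So $|y_{s,m}|\leq\rho^{-2^m}$ for all $s$ and $m$. Finally, $X=M_\gamma Y$, so for $m>s$ we get
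\[
|x_{s,m}|=\Bigl|\sum_j\xi_j^{2^s}y_{s+j,m}\Bigr|\leq\rho^{2^s-2^m}\leq1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{speclemma}
Let $O$ be a valuation ring of $K$ with residue field $k$. Let $X\in L_N(K)$ satisfy $f(X)\in O$ for all $f\in I$. Then there is a point $X_0\in L_N(k)$ such that, for every stable function $f$, the value $f(X)$ lies in $O$ and reduces to $f(X_0)$.
\end{lemma}

\begin{proof}
We use induction on the degree of $X$, for all $O$ at once. If $X$ is singular, take $X_0=0$. If $X$ is regular but not reduced, replace it by a point of $L_N$ of smaller degree in its orbit. If the entries of $X$ lie in $O$, take their reductions.

In the remaining case, choose an entry $\varpi^{-1}\notin O$ of $X$ such that $\varpi X$ has entries in $O$. In the notation of Remark~\ref{coarsening}, the entries of $X$ lie in $O_1$. Let $X_1\in L_N(K_1)$ be the reduction. It is enough to prove the lemma for $X_1$ and $\overline O$. The invariants have absolute value at most $1$ at $X_1$, but $X_1$ is not bounded. By Lemma~\ref{fatoulemma}, the point $X_1$ is singular or not reduced. Its degree is at most that of $X$, so one of the first two cases applies to it.
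\end{proof}

\begin{proof}[Proof of Theorem~\ref{stablethm}]
The restriction of an invariant to $L_N$ is stable by Lemma~\ref{singlemma}. This gives necessity.

Suppose that $\hat x$ is stable. Let $J\subset\cO(L_N)$ be the image of $I$, and let $J'=J[\hat x]$. Every element of $J'$ is stable. We show that $\operatorname{Spec}J'\to\operatorname{Spec}J$ is a universal homeomorphism.

Apply Lemma~\ref{speclemma} to the generic point of a component of $L_N$. It shows that $\hat x$ lies in every valuation ring containing the image of $J$. So $\hat x$ satisfies a monic equation over $J$ on that component. Multiplying these finitely many equations shows that $J'$ is integral over $J$. In particular, the map on spectra is surjective and universally closed.

Next, every prime of $J'$ is the center of a valuation ring at one of these generic points. By Lemma~\ref{speclemma}, every map from $J'$ to a field therefore becomes evaluation at a point of $L_N$ after the field is enlarged. Suppose that two such maps agree on $J$. By Lemma~\ref{seplemma}, the two points are both singular or lie in the same orbit. So the maps agree on $J'$, and the map on spectra is universally injective.

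A universal homeomorphism of perfect schemes is an isomorphism \cite[Lemma 3.8]{BS17}. So $J$ and $J'$ have the same perfect closure, and some $\hat x^{2^i}$ lies in $J$. It is homogeneous and defined over $\bF_2$, so it is the restriction of a homogeneous invariant over $\bF_2$. By Theorem~\ref{palmieri}, after increasing $i$ this invariant comes from a class $z\in\Ext_\cA$. By Theorem~\ref{wilkerson}, the image of $z$ in $\Ext_{\cA(N)}$ differs from $x^{2^i}$ by a nilpotent class. Hence $z^{2^j}$ maps to $x^{2^{i+j}}$ for large $j$.
\end{proof}

\subsection{\texorpdfstring{The image in $\pi_{*,*}\nu\tmf$}{The image in tmf}}

Let $E(2)=\cE_1\cap\cA(2)$ be the exterior algebra on $Q_0,Q_1,Q_2$.

\begin{proposition}\label{A2prop}
A class $x\in\Ext_{\cA(2)}$ of positive stem has a $2^m$-th power in the image of $\Ext_\cA$ if and only if it restricts to zero on $E(2)$.
\end{proposition}

\begin{proof}
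A class of positive stem in $\Ext_\cA$ is $h_0$-power torsion, and $\Ext_{E(2)}$ is a domain. This gives necessity.

The variety $L_2$ is the union of $L_2\cap V_1$, with coordinates $h_{10},h_{20},h_{30}$, and $L_2\cap V_2$, with coordinates $h_{20},h_{30},h_{21}$. If $x$ restricts to zero on $E(2)$, then $\hat x$ vanishes except at points $X$ with $h_{21}(X)\neq0$. Such a point is regular of level $2$, and $X_1=h_{21}(X)F^3$. If $X^\gamma\in L_2$, then $X_1\gamma$ has degree $3$, which forces $\gamma=1$. So $\hat x$ is stable, and Theorem~\ref{stablethm} applies.
\end{proof}

\begin{exmp}
Palmieri lists the invariants
\begin{align*}
f_1&=h_{20}^8h_{31}^4+h_{30}^8h_{21}^4+h_{21}^{11}h_{31},\\
f_2&=h_{40}^2h_{21}^3+h_{20}^2h_{21}^2h_{41}+h_{30}^2h_{21}h_{31}^2+h_{20}^2h_{31}^3 .
\end{align*}
On $L_2$, the first restricts to $h_{21}^4h_{30}^8$ and the second to zero. The polynomial $f_1^3+h_{20}^{16}f_2^4$ is divisible by $h_{21}^8$, and the quotient is an invariant which restricts to $h_{21}^4h_{30}^{24}$. Proposition~\ref{A2prop} shows that the ratio of the two exponents can be made arbitrarily large.
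\end{exmp}

\begin{theorem}\label{tmfthm}
For $x\in\pi_{k,w}\nu\tmf$ with $k>0$, the following are equivalent:
\begin{enumerate}
\item Some positive power of $x$ lies in the image of $\pi_{*,*}\nu\bS$.
\item The class $x^{\cl}\in\pi_k\tmf$ is torsion; that is, its modular form is zero.
\item For all large $m$, the class $x^{2^m}$ is the image of a $\tau$-power torsion class in $\pi_{*,*}\nu\bS$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (1). The positive stable stems are finite, and $\pi_*\tmf$ modulo torsion is a subring of the ring of modular forms, which is a domain. So (1) implies (2).

Assume (2). There is a ring map $\tmf\to\tmf_1(3)$ which induces the restriction $\Ext_{\cA(2)}\to\Ext_{E(2)}$ on $\E_2$-pages \cite{LN14}. The Adams spectral sequence of $\tmf_1(3)$ is concentrated in even stems, so $\pi_{*,*}\nu\tmf_1(3)$ has no $\tau$-torsion. Since $\pi_*\tmf_1(3)$ is torsion-free, the image of $x$ is zero. Hence $\bar x$ restricts to zero on $E(2)$.

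By Proposition~\ref{A2prop} and Theorem~\ref{spherethm}(1), there are an integer $i$ and a $\tau$-power torsion class $y\in\pi_{*,*}\nu\bS$ whose image $x'\in\pi_{*,*}\nu\tmf$ satisfies $\bar x'=\bar x^{2^i}$. We have $x'^{\cl}=0$. The ring $\MU_*\tmf$ is torsion-free \cite[Section 5]{Mat16}, so $x^{\cl}$ is nilpotent by \cite{DHS88}. Lemma~\ref{powerlemma} now shows that $y^{2^j}$ maps to $x^{2^{i+j}}$ for all large $j$.
\end{proof}

\begin{remark}
The ring $\Ext_{\cA(2)}$ contains the polynomial algebra $\bF_2[g,w_1,w_2]$, and $\kappabar B^aM^c$ reduces to $gw_1^aw_2^{4c}$ \cite{Mar22}. So this class is non-nilpotent, and Theorem~\ref{tmfthm} applies to it because $\kappabar^{\cl}$ is torsion. For each pair $(a,c)$, we obtain a polynomial algebra on one generator in $\Ext_\cA$, detected by $\tmf$, whose elements of positive degree are all hit by Adams differentials of bounded length.
\end{remark}

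\end{document}
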